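\documentclass[reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,enumerate,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\DeclareMathOperator*{\Avg}{Avg}
\DeclareMathOperator{\ord}{ord}

\title[The optimal pronilfactor for polynomial return times]{The optimal pronilfactor for polynomial return-time sets in minimal systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Kousek showed that return-time sets along $d$ polynomials in a minimal system agree, up to a set that is not piecewise syndetic, with those in a pronilfactor whose step depends on the polynomials. We determine the smallest admissible step for every polynomial tuple and show that it never exceeds $d-1$, whatever the degrees. Along the way we settle two problems on Host--Kra complexity. The factor $Z_{\ell-1}$ is characteristic for ergodic averages along any $\ell\geq2$ nonconstant, essentially distinct polynomials, and Host--Kra complexity can be strictly larger than Weyl complexity.
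\end{abstract}

\maketitle

\section{Introduction}

By a \emph{system} $(X,T)$ we mean a homeomorphism $T$ of a compact metric space $X$. The \emph{return-time set} of $U_1,\ldots,U_d\subset X$ along $p=(p_1,\ldots,p_d)\in\Z[n]^d$ is
\[
R_p(U_1,\ldots,U_d)=\{n\in\Z: T^{-p_1(n)}U_1\cap\cdots\cap T^{-p_d(n)}U_d\neq\emptyset\}.
\]
We always assume that $d\geq2$ and that $p$ is \emph{essentially distinct}, that is, $p_i-p_j$ is nonconstant for $i\ne j$. For a minimal system and $k\in\N\cup\{\infty\}$, where $\N=\{1,2,\ldots\}$, let $\pi_k:X\to X_k$ be the map onto the maximal $k$-step pronilfactor. For open sets $U_i$ put
\[
R_p^k(U_1,\ldots,U_d)=R_p((\pi_kU_1)^\circ,\ldots,(\pi_kU_d)^\circ).
\]
This set contains $R_p(U_1,\ldots,U_d)$. Two partial converses have been studied. Both are statements about all minimal systems and all nonempty open sets $U_1,\ldots,U_d$:
\begin{align}
&R_p^k(U_1,\ldots,U_d)\neq\emptyset\ \Longrightarrow\ R_p(U_1,\ldots,U_d)\neq\emptyset,\label{lift}\\
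&R_p^k(U_1,\ldots,U_d)\setminus R_p(U_1,\ldots,U_d)\ \text{ is not piecewise syndetic}.\label{small}
\end{align}
Following work of Glasner, Huang, Shao, Weiss and Ye \cite{GHSWY} on linear polynomials, Qiu proved the first for $k=\infty$. Glasscock, Koutsogiannis, Le, Moreira, Richter and Robertson then proved the second.

\begin{theorem}[{\cite[Theorem B]{Qiu}, \cite[Theorems 1.1 and A]{GKLMRR}}]\label{infty}
Both \eqref{lift} and \eqref{small} hold for $k=\infty$.
\end{theorem}

Ye and Yu \cite{YY} obtained \eqref{lift} for some finite $k$ depending on $p$. Kousek did the same for \eqref{small}, answering \cite[Question 5.1]{GKLMRR}.

\begin{theorem}[{\cite[Theorem A]{Kou}}]\label{kousek}
Statement \eqref{small} holds for a finite $k$, which can be taken to be the Host--Kra complexity of $p$ plus one.
\end{theorem}

The general bound for this complexity used in \cite{Kou} comes from \cite{Lei05c} and depends on the degrees of the polynomials. The only lower bound quoted there concerns $(0,n,2n)$. This leaves the following question.

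\begin{question}
What is the least $k$ for which \eqref{small} holds? Is it bounded in terms of $d$ alone?
\end{question}

The answer involves polynomial identities in several independent copies of the pattern. For $r\in\N$ and $Q=(Q_1,\ldots,Q_d)\in\Q[u_1,\ldots,u_r]^d$, let $\deg Q$ be the largest total degree of the $Q_i$, and consider the polynomial
\[
S_Q(x,n)=\sum_{i=1}^dQ_i\big(x_1+p_i(n_1),\ldots,x_r+p_i(n_r)\big)
\]
in $2r$ variables. With $r$ ranging over $\N$, define
\[
c(p)=\sup\{\deg Q: S_Q=0\},\qquad
\kappa(p)=\sup\{\deg Q: S_Q\text{ does not depend on }x\}.
\]

\begin{thmx}\label{A}
Let $p\in\Z[n]^d$ be essentially distinct and let $k\in\N$.
\begin{enumerate}[\rm(i)]
\item Statement \eqref{small} holds if and only if $k\geq\kappa(p)$.
\item Statement \eqref{lift} holds if and only if $k\geq c(p)$.
\item We have $c(p)\leq\kappa(p)\leq c(p)+1\leq d-1$.
\end{enumerate}
In particular, \eqref{small} always holds with $k=d-1$.
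\end{thmx}

The bound $d-1$ is attained by $p=(0,n,\ldots,(d-1)n)$, because the $(d-1)$-st difference of $x^{d-1}$ does not depend on $x$. Only $r\leq d-1$ matters in the definitions (see the first step in the proof of Proposition \ref{lower}), so $c(p)$ and $\kappa(p)$ can be computed by finite linear algebra.

The proof also determines the \emph{Host--Kra complexity} of $p$. By this we mean the least $s\geq0$ such that, in every totally ergodic system, the averages of
\begin{equation}\label{corr}
I(n)=\int T^{p_1(n)}f_1\cdots T^{p_d(n)}f_d\,d\mu
\end{equation}
tend to $0$ whenever one of the bounded functions $f_i$ is orthogonal to the Host--Kra factor $Z_s$. If complexity is defined through $L^2$ averages, as in \cite{Kou}, the zero polynomial is in effect adjoined to $p$. This can only increase the value.

\begin{thmx}\label{B}
The Host--Kra complexity of $p$ equals $c(p)$, and so is at most $d-2$. Moreover, let $\ell\geq2$ and let $q_1,\ldots,q_\ell\in\Z[n]$ be nonconstant and essentially distinct. Then, in every ergodic system,
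\[
\frac1N\sum_{n=1}^NT^{q_1(n)}f_1\cdots T^{q_\ell(n)}f_\ell\longrightarrow0\quad\text{in }L^2(\mu)
\]
whenever $f_1,\ldots,f_\ell\in L^\infty(\mu)$ and $\E(f_i|Z_{\ell-1})=0$ for some $i$.
\end{thmx}

The question of this bound goes back to the work of Bergelson, Leibman and Lesigne \cite{BLL}. It appears in Frantzikinakis's problem list \cite{Fra16}, where it is recorded as open even for Weyl systems. For earlier cases see \cite{Fra08} ($\ell\leq3$) and \cite{Lei10,Kuc23}.

Let $w(p)$ be defined like $c(p)$, but with $r=1$ only. This is Kuca's algebraic complexity, and it equals the Weyl complexity of $p$ \cite[Theorem 1.18]{Kuc23}. Host--Kra and Weyl complexity have been conjectured to coincide; see \cite{BLL,Kuc23} and \cite[Problem 33]{Kuc26}. They do not.

\begin{thmx}\label{C}
There is an essentially distinct $p\in\Z[n]^{14}$ with $w(p)=3$ and $c(p)=\kappa(p)=4$. For this tuple the Host--Kra complexity exceeds the Weyl complexity, and the step given by Theorem \ref{kousek} is not the least possible.
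\end{thmx}

Theorems \ref{A} and \ref{B} are proved in Section \ref{main}, and Theorem \ref{C} in Appendix \ref{example}. Appendix \ref{density} shows that ``not piecewise syndetic'' in \eqref{small} cannot be strengthened to ``of density zero'', even when $k=\infty$.

\section{Preliminaries}

We write $\Avg_{n\in\Phi}$ for the average over a finite set $\Phi$. Adding constants to the $p_i$ only translates the sets $U_i$, the functions $f_i$ and the polynomials $Q_i$. We therefore assume from now on that $p_i(0)=0$ for all $i$.

\subsection{Combinatorics}

A subset of $\Z$ is \emph{syndetic} if it has bounded gaps, and \emph{thick} if it contains arbitrarily long intervals. It is \emph{piecewise syndetic} if it is the intersection of a syndetic set and a thick set. By Brown's lemma, a union of two sets that are not piecewise syndetic is not piecewise syndetic.

\begin{lemma}[{\cite[Lemma 2.1]{GKLMRR}; see also \cite[Lemma 2.2]{Kou}}]\label{comb}
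Let $B\subset A\subset\Z$. If $\bigcap_{t\in F}(B-t)$ is syndetic for every finite nonempty $F\subset A$, then $A\setminus B$ is not piecewise syndetic.
\end{lemma}

\subsection{Ergodic theory and uniformity seminorms}

Let $(X,\mu,T)$ be ergodic and invertible. It suffices throughout to consider real-valued functions. The seminorm $\|f\|_{U^t}$ is the $2^t$-th root of the iterated Ces\`aro limit, in $h_1,\ldots,h_t$, of $\int\prod_{\epsilon\in\{0,1\}^t}T^{\epsilon\cdot h}f\,d\mu$. By \cite{HK05}, it vanishes exactly when $\E(f|Z_{t-1})=0$. Here $Z_0$ is trivial, and for $s\geq1$ the factor $Z_s$ is the largest one that is an inverse limit of $s$-step nilsystems.

\begin{theorem}[{\cite{Lei05c}; see \cite[Theorem 3.3]{Kou}}]\label{pet}
There is $K=K(p)$ such that, if $\E(f_i|Z_K)=0$ for some $i$, then the sequence \eqref{corr} satisfies $\Avg_{n\in\Phi_N}|I(n)|\to0$ along every F\o lner sequence $(\Phi_N)$.
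\end{theorem}

The next statement is the uniform polynomial Szemer\'edi theorem for commuting transformations, applied on $X^m$.

\begin{theorem}[\cite{BL,BM}]\label{psz}
If $A_1,\ldots,A_m$ have positive measure and $q_{j,i}\in\Z[n]$ vanish at $0$, then
\[
\liminf_{N-M\to\infty}\ \Avg_{M\leq n<N}\ \prod_{j=1}^m\mu\Big(\bigcap_{i=1}^dT^{-q_{j,i}(n)}A_j\Big)>0.
\]
In particular, $R_p(U,\ldots,U)$ is syndetic for every nonempty open set $U$ in a minimal system.
\end{theorem}

\subsection{Topological dynamics and pronilsystems}

Factor maps between minimal systems are \emph{semiopen}: the image of a nonempty open set has nonempty interior. Factor maps between minimal distal systems are open. The system $X_\infty$ is distal and has a unique invariant measure $\mu$. Write $\pi_k=\phi_k\circ\pi_\infty$. The map $\phi_k:X_\infty\to X_k$ realises the factor $Z_k$ of $(X_\infty,\mu,T)$, and it has the following property.

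\begin{proposition}[{\cite[proof of Theorem 3.6]{YY}, \cite[Proposition 3.6]{Kou}}]\label{support}
If $V_1,\ldots,V_d\subset X_\infty$ are open and $\bigcap_i\phi_kV_i\neq\emptyset$, then $\int\prod_i\E(1_{V_i}|Z_k)\,d\mu>0$.
\end{proposition}

\subsection{Nilmanifolds}\label{nil}

The notation $G/\Gamma$ always refers to a connected, simply connected nilpotent Lie group $G$ and a lattice $\Gamma$. The Lie algebra $\g$ has the rational structure $\g_\Q=\operatorname{span}_\Q\log\Gamma$. If $\h$ is a rational subalgebra and $H=\exp\h$, then $H\Gamma/\Gamma$ is a closed subnilmanifold, and we write $m_H$ for its Haar measure. We use the following facts from \cite{Lei05a,Lei05b}; see also \cite{HK18}.

\begin{enumerate}[(N1)]
\item Every nilsystem embeds in a translation on some $G/\Gamma$.
\item If $g:\Z\to G$ is polynomial, then $g(x)\Gamma=\eta(T^xy)$ for some minimal nilsystem $(X,T)$, some $y\in X$ and some continuous $\eta:X\to G/\Gamma$.
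\item Ergodic nilsystems are minimal, and minimal nilsystems are uniquely ergodic. If such a system has $M$ connected components, then $T^M$ is totally ergodic on each of them.
\item If $g:\Z^m\to G$ is polynomial, then $g(v)\Gamma$ is \emph{well distributed} in $G/\Gamma$ (equidistributed along every F\o lner sequence) if and only if its projection to the torus $G/[G,G]\Gamma$ is.
\end{enumerate}

Suppose that $\g=\g_1\supset\cdots\supset\g_{s+1}=0$ are rational subspaces with $[\g_i,\g_j]\subset\g_{i+j}$. If $b_j\in\g_j$ and $F\in C(G/\Gamma)$, then $x\mapsto F(\exp(\sum_{j\geq1}x^jb_j)\Gamma)$ is a \emph{nilsequence of degree at most $s$}. We need the Wiener--Wintner theorem for such sequences.

\begin{theorem}[\cite{EZK}, extending \cite{HK09}]\label{ww}
Let $(X,\mu,T)$ be ergodic, let $s\geq1$, and let $f\in L^\infty(\mu)$ satisfy $\E(f|Z_s)=0$. Then almost every $y$ has the property that $\Avg_{1\leq x\leq N}f(T^xy)\psi(x)\to0$ for all nilsequences $\psi$ of degree at most $s$.
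\end{theorem}

\section{Proof of main theorem}\label{main}

We first reduce the positive statements to infinite-step pronilsystems. Next we prove part (iii) of Theorem \ref{A}, which is purely algebraic. We then show that $c(p)$ and $\kappa(p)$ control the correlation sequences \eqref{corr}, and transfer this to return times by the method of \cite{GKLMRR,Kou}. Finally we construct nilsystems showing that no smaller step works.

\subsection{A reduction to infinite-step pronilsystems}

The ``if'' directions of Theorem \ref{A}(i) and (ii) follow from the next result.

\begin{theorem}\label{pronil}
Let $k\in\N$ and let $V_1,\ldots,V_d\subset X_\infty$ be nonempty open sets. Put $A=R_p(\phi_kV_1,\ldots,\phi_kV_d)$ and $B=R_p(V_1,\ldots,V_d)$. If $k\geq\kappa(p)$, then $A\setminus B$ is not piecewise syndetic. If $k\geq c(p)$ and $A\neq\emptyset$, then $B\neq\emptyset$.
\end{theorem}

To see this, take $V_i=(\pi_\infty U_i)^\circ$, so that $B=R_p^\infty(U_1,\ldots,U_d)$. The set $\phi_kV_i$ is an open subset of $(\pi_kU_i)^\circ$. It is also dense there. Indeed, if $W\subset(\pi_kU_i)^\circ$ is nonempty and open, then the interior of $\pi_\infty(U_i\cap\pi_k^{-1}W)$ is a nonempty subset of $V_i$ that $\phi_k$ maps into $W$. Finitely many dense open subsets of a nonempty open set intersect, so $A=R_p^k(U_1,\ldots,U_d)$. Theorems \ref{infty} and \ref{pronil}, together with Brown's lemma, now give both assertions.

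\subsection{The degree of a polynomial identity}

A nontrivial combination of $d$ distinct exponentials $e^{\alpha\lambda}$ vanishes to order at most $d-1$ at $\lambda=0$. We show that this remains true with power series as coefficients, provided that the exponents are polynomials in a second variable.

\begin{lemma}\label{order}
Let $d\geq1$, and let $p_1,\ldots,p_d\in\Q[n]$ be distinct and vanish at $0$. Let $c_1,\ldots,c_d\in\Q[[\lambda]]$ be nonzero, and put $v=\min_i\ord c_i$. Then
\[
F=\sum_{i=1}^dc_i(\lambda)e^{\lambda p_i(n)}\in\Q[n][[\lambda]]
\]
has order at most $v+d-1$ in $\lambda$.
\end{lemma}

\begin{proof}
After multiplying by $e^{-\lambda p_1}$, we may assume that one of the $p_i$ is zero. Let $t$ be the largest degree of the $p_i$, with $t=0$ if $d=1$. Define the \emph{$t$-weight} of a monomial $n^a\lambda^j$ to be $a-tj$. All monomials of $F$ have $t$-weight at most $0$. We prove the following by induction on $d$.

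\smallskip\noindent\emph{Claim.} Among the monomials of $F$ of maximal $t$-weight there is one, $n^a\lambda^j$, with $a\leq td$ and $j\leq v+d-1$.
\smallskip

For $d=1$ take $\lambda^v$. Let $d\geq2$, so that $t\geq1$. Partition the indices into classes $C$ according to the coefficient $\alpha_C$ of $n^t$ in $p_i$. There are at least two classes. Choose a polynomial $p_C$ from each class and write
\[
F=\sum_Ce^{\lambda p_C}F_C,\qquad F_C=\sum_{i\in C}c_ie^{\lambda(p_i-p_C)}.
\]
The induction hypothesis applies to $F_C$, with parameters $t_C<t$ and $v_C$. It gives a monomial $n^{a_C}\lambda^{j_C}$ of $F_C$ of maximal $t_C$-weight such that
\[
a_C\leq t_C|C|<t|C|,\qquad j_C\leq v_C+|C|-1.
\]
Suppose that $n^a\lambda^j$ has maximal $t$-weight in $F_C$. Then $a-tj\geq a_C-tj_C$ and $a-t_Cj\leq a_C-t_Cj_C$. These two inequalities give
\begin{equation}\label{mono}
j\leq j_C\quad\text{and}\quad a\leq a_C.
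\end{equation}

Let $W\leq0$ be the largest $t$-weight occurring in any $F_C$, and write $W=a_0-tj_0$ with $0\leq a_0<t$. Put $z=\lambda n^t$. The monomials of $t$-weight $W$ are exactly $n^{a_0}\lambda^{j_0}z^m$ with $m\geq0$. So the part of $F_C$ of weight $W$ is $n^{a_0}\lambda^{j_0}f_C(z)$, and $f_C$ is a polynomial by \eqref{mono}. Put $e_C=1+\deg f_C$, with $e_C=0$ if $f_C=0$. Then
\begin{equation}\label{eC}
e_C\leq|C|\quad\text{and}\quad j_0+e_C\leq v_C+|C|.
\end{equation}
Indeed, if $f_C\neq0$, then \eqref{mono} gives $t\deg f_C\leq a_C<t|C|$ and $j_0+\deg f_C\leq j_C$. If $f_C=0$, then $a_0-tj_0\geq a_C-tj_C\geq-tj_C$, and $a_0<t$ forces $j_0\leq j_C$.

The series $e^{\lambda p_C}$ equals $e^{\alpha_Cz}$ plus terms of negative weight. Hence $F$ has no terms of weight greater than $W$, and its part of weight $W$ is
\[
n^{a_0}\lambda^{j_0}f(z),\qquad f(z)=\sum_Cf_C(z)e^{\alpha_Cz}.
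\]
The $\alpha_C$ are distinct and some $f_C$ is nonzero, so $f\neq0$. Since $f$ is annihilated by $\prod_C(\partial_z-\alpha_C)^{e_C}$, its order $m$ at $0$ is at most $\sum_Ce_C-1\leq d-1$. The monomial $n^{a_0+tm}\lambda^{j_0+m}$ occurs in $F$, has maximal weight, and satisfies $a_0+tm<td$. Finally, choose a class $C_1$ with $v_{C_1}=v$. By \eqref{eC},
\[
j_0+m\leq(j_0+e_{C_1})+\sum_{C\neq C_1}e_C-1\leq v+d-1.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}(iii)]
Clearly $c(p)\leq\kappa(p)$. Since $S_{\partial_aQ}=\partial_{x_a}S_Q$, we also have $\kappa(p)\leq c(p)+1$. It remains to show that $S_Q=0$ implies $\deg Q\leq d-2$.

First let $r=1$; in this case we also allow $d=1$. Suppose that $\deg Q=s\geq0$. Write $Q_i(u)=\sum_{j\leq s}q_{ij}u^j/j!$ and put $c_i(\lambda)=\sum_jq_{ij}\lambda^{s-j}$. Some $c_i$ has order $0$. For $0\leq l\leq s$, the coefficient of $\lambda^{s-l}$ in $\sum_ic_ie^{\lambda p_i}$ is
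\[
\sum_iQ_i^{(l)}(p_i(n))=\partial_x^lS_Q(0,n)=0.
\]
Lemma \ref{order}, applied to the nonzero $c_i$, gives $s+1\leq d-1$.

Now let $r$ be arbitrary, and let $\mathcal P\subset\Q[u]$ be the space of polynomials of degree at most $\deg Q$. Let $J\subset\{2,\ldots,d\}$ and $a\geq|J|$. On $\mathcal P^{\{1\}\cup J}$ consider the functionals
\[
(q_i)\mapsto\sum_{i\in\{1\}\cup J}q_i(x+p_i(n)),\qquad(x,n)\in\Z^2.
\]
By the case $r=1$, the coefficient $[u^a]q_1$ vanishes on their common kernel, so it is a linear combination of them. Thus there is a finitely supported $\nu_{J,a}:\Z^2\to\Q$ such that, for all $q\in\mathcal P$,
\[
\sum_{x,n}\nu_{J,a}(x,n)\,q(x+p_i(n))=
\begin{cases}[u^a]q&\text{if }i=1,\\0&\text{if }i\in J.\end{cases}
\]
If $a_1+\cdots+a_r\geq d-1$, split $\{2,\ldots,d\}$ into possibly empty sets $J_1,\ldots,J_r$ with $|J_l|\leq a_l$. Multiply the identity $S_Q(x,n)=0$ by $\prod_l\nu_{J_l,a_l}(x_l,n_l)$ and sum over all the variables. Each term with $i\geq2$ vanishes, because $i$ lies in some $J_l$. What remains is $[u_1^{a_1}\cdots u_r^{a_r}]Q_1=0$. So $\deg Q_1\leq d-2$, and by symmetry the same holds for every $Q_i$.
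\end{proof}

\subsection{A key intermediate result}

Note that $\kappa(p)\geq1$, as $Q=(u,-u,0,\ldots,0)$ shows.

\begin{theorem}\label{key}
Let $(X,\mu,T)$ be ergodic, let $f_1,\ldots,f_d:X\to[-1,1]$ be measurable, let $I$ be as in \eqref{corr}, and let $(\Phi_N)$ be a F\o lner sequence.
\begin{enumerate}[\rm(a)]
\item Let $s\geq c(p)$, and assume total ergodicity if $s=0$. Then
\[
\limsup_N\Big|\Avg_{n\in\Phi_N}I(n)\Big|\leq\min_i\|\E(f_i|Z_s)\|_2.
\]
\item Let $s\geq\kappa(p)$. Then
\[
\limsup_N\Avg_{n\in\Phi_N}I(n)^2\leq\min_i\|\E(f_i|Z_s)\|_2.
\]
\end{enumerate}
\end{theorem}

To treat both parts at once, let $L=(L_1,\ldots,L_D)$ denote either of the tuples
\[
L^{(1)}(x,n)=(x+p_i(n))_{i\leq d},\qquad
L^{(2)}(x,x',n)=\big((x+p_i(n))_{i\leq d},\,(x'+p_i(n))_{i\leq d}\big).
\]
We write $v\in\Z^m$ for its argument, so $m$ is $2$ or $3$. An \emph{$L$-relation} is a tuple $Q\in\Q[u_1,\ldots,u_r]^D$ such that
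\[
\sum_{i=1}^DQ_i(L_i(v_1),\ldots,L_i(v_r))=0\quad\text{for all }v_1,\ldots,v_r\in\Z^m.
\]
The largest degree of an $L^{(1)}$-relation is $c(p)$. The largest degree of an $L^{(2)}$-relation is $\kappa(p)$. Indeed, if $S_Q(x,n)+S_{Q'}(x',n)=0$, then both terms depend only on $n$. Conversely, if $S_Q$ depends only on $n$, then $(Q,-Q)$ is an $L^{(2)}$-relation.

Call a map $g:\Z^m\to G$ \emph{pure} if it is given by a finite sum
\[
g(v)=\exp\Big(\sum_\omega\theta_\omega q_\omega(v)\Big),
\]
where $1$ and the real numbers $\theta_\omega$ are linearly independent over $\Q$, and the $q_\omega$ are polynomials with coefficients in $\g_\Q$ and $q_\omega(0)=0$. The next two lemmas are a variant of the factorisation theorems of Leibman \cite{Lei05a} and Green and Tao \cite{GT12}. A related use of the Lie algebra, for linear patterns, is due to Altman \cite{Alt}.

\begin{lemma}\label{equi}
Let $g$ be pure, let $\h$ be the Lie algebra generated by the values of the $q_\omega$ (equivalently, by their coefficients), and let $H=\exp\h$. Then, for every $M\in\N$, the sequence $g(v)\Gamma$ is well distributed in $H\Gamma/\Gamma$ along each coset of $M\Z^m$.
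\end{lemma}

\begin{proof}
The algebra $\h$ is rational and $g$ takes values in $H$. A nontrivial character of $H/[H,H](H\cap\Gamma)$ has the form $e^{2\pi i\xi\circ\log}$, where $\xi\neq0$ is a rational functional on $\h$ vanishing on $[\h,\h]$. Some $\xi\circ q_\omega$ is nonzero, hence nonconstant. So, for every $v_0\in\Z^m$, some nonconstant monomial has an irrational coefficient in $\sum_\omega\theta_\omega\xi(q_\omega(v_0+Mv))$. Apply Weyl's theorem and (N4).
\end{proof}

\begin{lemma}\label{factor}
Let $(X,T)$ be a nilsystem, let $y\in X$, and let $f_1,\ldots,f_D:X\to[-1,1]$ be continuous. There are a nilmanifold $G/\Gamma$, a pure $g:\Z\to G$, an integer $M\in\N$, and continuous functions $F_{i,x}:G/\Gamma\to[-1,1]$ depending only on $i$ and $x\bmod M$, such that
\[
f_i(T^xy)=F_{i,x}(g(x)\Gamma)\quad\text{for all }x\in\Z.
\]
\end{lemma}

\begin{proof}
By (N1), Tietze's theorem and a conjugation of the lattice, we can write $f_i(T^xy)=F_i(a^x\Gamma_0)$ with $F_i:G/\Gamma_0\to[-1,1]$ continuous. Fix a $\Q$-linear map $\varphi:\R\to\Q$ with $\varphi(1)=1$. It induces a projection $\g=\g_\Q\otimes_\Q\R\to\g_\Q$ that preserves every rational subspace. We apply it to polynomials coefficient by coefficient. Define
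\[
g_1(x)=a^x,\qquad g_{j+1}=g_j\exp(-\varphi(\log g_j)).
\]
Let $\g^{(1)}=\g\supset\g^{(2)}\supset\cdots$ be the lower central series. Suppose that $\varphi(\log g_j)$ has coefficients in $\g^{(j)}$. The Baker--Campbell--Hausdorff formula gives
\[
\log g_{j+1}\equiv\log g_j-\varphi(\log g_j)\pmod{\g^{(j+1)}},
\]
so $\varphi(\log g_{j+1})$ has coefficients in $\g^{(j+1)}$. After finitely many steps we obtain $a^x=g(x)\gamma(x)$, where $\log g$ and $\log\gamma$ are polynomials vanishing at $0$, $\varphi(\log g)=0$, and $\log\gamma$ has coefficients in $\g_\Q$. In a rational basis, the coordinates of the coefficients of $\log g$ span a $\Q$-subspace of $\ker\varphi$. Taking the $\theta_\omega$ to be a basis of this subspace shows that $g$ is pure.

The rational polynomial sequence $\gamma(x)\Gamma_0$ is periodic \cite[Appendix A]{GT12}, say with period $M$. The group $\Gamma=\bigcap_x\gamma(x)\Gamma_0\gamma(x)^{-1}$ therefore has finite index in $\Gamma_0$, and it defines the same rational structure. Put $F_{i,x}(h\Gamma)=F_i(h\gamma(x)\Gamma_0)$.
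\end{proof}

\begin{proposition}\label{upper}
Suppose that every $L$-relation has degree at most $s$. Let $(X,\mu,T)$ be an ergodic nilsystem, totally ergodic if $s=0$, and let $f_1,\ldots,f_D:X\to[-1,1]$ be continuous. Then, for almost every $y$, the averages of $\prod_if_i(T^{L_i(v)}y)$ converge along every F\o lner sequence in $\Z^m$ to a number $\Lambda$ with $|\Lambda|\leq\min_i\|\E(f_i|Z_s)\|_2$.
\end{proposition}

\begin{proof}
We prove the bound for $i=1$; the other indices are treated in the same way. Put $f=\E(f_1|Z_s)$. For almost every $y$ we have $\Avg_{1\leq x\leq N}f(T^xy)^2\to\|f\|_2^2$ and
\begin{equation}\label{orth}
\Avg_{1\leq x\leq N}(f_1-f)(T^xy)\,\psi(x)\to0
\end{equation}
for all nilsequences $\psi$ of degree at most $s$ if $s\geq1$, and for all periodic $\psi$ if $s=0$. This follows from Theorem \ref{ww} and Birkhoff's theorem. Fix such a point $y$ and apply Lemma \ref{factor}.

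Write $q_\omega(u)=\sum_{j\geq1}u^jb_{\omega,j}$. After passing to a subnilmanifold, we may assume that the $b_{\omega,j}$ generate $\g$. Let $\g_l$ be the span of the left-normed brackets
\begin{equation}\label{bracket}
[b_{\omega_1,j_1},\ldots,b_{\omega_r,j_r}],\qquad r\geq1,
\end{equation}
with $j_1+\cdots+j_r\geq l$. These spaces are rational and eventually zero. Moreover $\g_1=\g$, and $[\g_l,\g_{l'}]\subset\g_{l+l'}$ by the Jacobi identity.

The map $v\mapsto(g(L_i(v)))_{i\leq D}$ is pure. Let $\h\subset\g^D$ and $H$ be given by Lemma \ref{equi}. We claim that
\begin{equation}\label{contain}
(\g_{s+1})^D\subset\h.
\end{equation}
Let $(\xi_1,\ldots,\xi_D)$ be a rational functional on $\g^D$ vanishing on $\h$. Brackets in $\g^D$ are computed coordinatewise. Hence, for any $\omega_1,\ldots,\omega_r$, the polynomials
\[
Q_i(u_1,\ldots,u_r)=\xi_i\big([q_{\omega_1}(u_1),\ldots,q_{\omega_r}(u_r)]\big)
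\]
form an $L$-relation, and so have degree at most $s$. The coefficient of $u_1^{j_1}\cdots u_r^{j_r}$ in $Q_i$ is the value of $\xi_i$ on \eqref{bracket}. Thus each $\xi_i$ vanishes on $\g_{s+1}$. Since $\h$ is rational, this proves \eqref{contain}.

Let $G_{s+1}=\exp\g_{s+1}$. Let $\bar F_x$ be the continuous function obtained by averaging $F_{1,x}$ over the fibres of $G/\Gamma\to G/G_{s+1}\Gamma$. By Lemma \ref{equi}, the limit $\Lambda$ exists and
\[
\Lambda=\Avg_{v\bmod M}\int F_{1,L_1(v)}\otimes\cdots\otimes F_{D,L_D(v)}\,dm_H.
\]
By \eqref{contain}, $m_H$ is invariant under $G_{s+1}$ acting on the first coordinate, so we may replace $F_{1,L_1(v)}$ by $\bar F_{L_1(v)}$. The first marginal of $m_H$ is $m_G$, and $L_1(v)$ is uniformly distributed modulo $M$. Therefore $|\Lambda|\leq\sigma$, where
\[
\sigma^2=\Avg_{x\bmod M}\int\bar F_x^2\,dm_G=\Avg_{x\bmod M}\int F_{1,x}\bar F_x\,dm_G.
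\]
Put $\psi(x)=\bar F_x(g(x)\Gamma)$. If $s=0$, then $\psi$ is periodic. If $s\geq1$, it is a nilsequence of degree at most $s$ on $(G/G_{s+1}\Gamma)\times(\R/\Z)$, where the second factor records $x/M$. Lemma \ref{equi}, applied to $g$, gives
\[
\sigma^2=\lim_N\Avg_{1\leq x\leq N}\psi(x)^2=\lim_N\Avg_{1\leq x\leq N}f_1(T^xy)\psi(x).
\]
By \eqref{orth} and the Cauchy--Schwarz inequality, $\sigma^2\leq\|f\|_2\,\sigma$. Hence $|\Lambda|\leq\|f\|_2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{key}]
By Theorem \ref{pet}, we may replace every $f_i$ by $\E(f_i|Z_K)$ for a large $K\geq s$. Both sides of each inequality are $L^2$-continuous in the $1$-bounded functions $f_i$. The system $Z_K$ is an inverse limit of nilsystems, and the factor $Z_s$ of each of these is contained in the factor $Z_s$ of $X$. So we may assume that $X$ is a nilsystem and that the $f_i$ are continuous.

By unique ergodicity, $I(n)=\lim_M\Avg_{1\leq x\leq M}\prod_if_i(T^{x+p_i(n)}y)$ for all $n$ and $y$. Let $M_N\to\infty$ sufficiently fast. Part (a) follows from Proposition \ref{upper} for $L^{(1)}$ and the F\o lner sets $[1,M_N]\times\Phi_N$. Part (b) follows by using $L^{(2)}$, the functions $f_1,\ldots,f_d,f_1,\ldots,f_d$, and the sets $[1,M_N]^2\times\Phi_N$.
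\end{proof}

\subsection{Proof of Theorem \ref{pronil}}

We follow the scheme of \cite{Kou}; compare also \cite{OQY}. Put $f_i=\E(1_{V_i}|Z_k)$ and
\[
a(n)=\mu\Big(\bigcap_iT^{-p_i(n)}V_i\Big),\qquad b(n)=\int\prod_iT^{p_i(n)}f_i\,d\mu.
\]
If $t\in A$, then $b(t)>0$ by Proposition \ref{support}. So there are $\delta_t>0$ and a set $A_t$ of positive measure on which $T^{p_i(t)}f_i>\delta_t$ for all $i$. Then
\[
b(n+t)\geq\delta_t^d\,\mu\Big(\bigcap_iT^{-(p_i(n+t)-p_i(t))}A_t\Big).
\]
By Theorem \ref{psz}, for every finite nonempty $F\subset A$,
\begin{equation}\label{positive}
\liminf_{N-M\to\infty}\ \Avg_{M\leq n<N}\ \prod_{t\in F}b(n+t)>0.
\end{equation}
By telescoping, $a-b$ is a sum of $d$ sequences of the form \eqref{corr}, each involving a function orthogonal to $Z_k$.

Let $k\geq\kappa(p)$. By Theorem \ref{key}(b), the averages of $|a-b|$ tend to $0$ along every F\o lner sequence. So \eqref{positive} holds with $a$ in place of $b$, and $\bigcap_{t\in F}(B-t)$ is syndetic. Lemma \ref{comb} gives the first assertion.

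Let $k\geq c(p)$ and $A\neq\emptyset$. By Theorem \ref{key}(a), the averages of $a-b$ tend to $0$. By \eqref{positive} with $|F|=1$, we have $a(n)>0$ for some $n$, so $B\neq\emptyset$.\qed

\subsection{Optimality of the step}

Every relation produces an obstruction in some nilsystem.

\begin{proposition}\label{lower}
Let $Q$ be an $L$-relation with $\deg Q=\deg Q_1=t\geq1$. There are a totally ergodic nilsystem $(X,\mu,T)$, a point $y\in X$, and nonempty open sets $U,U'\subset X$ such that:
\begin{enumerate}[\rm(a)]
\item no $v\in\Z^m$ satisfies both $T^{L_1(v)}y\in U'$ and $T^{L_i(v)}y\in U$ for all $i\geq2$;
\item $\E(1_U|Z_{t-1})=\E(1_{U'}|Z_{t-1})$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Normalising the relation.} Since $L(0)=0$, setting some of the variables $u_l$ equal to zero in $Q$ gives another relation. By inclusion--exclusion, the terms of $Q$ that involve exactly a given set of variables also form a relation. We may therefore assume that every $Q_i$ is divisible by $u_1\cdots u_r$. In particular, $r\leq t$.

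\emph{The system.} Take symbols $b_{\omega,j}$ of weight $j$, for $1\leq\omega\leq r$ and $1\leq j\leq t$. Let $\mathcal A$ be the free real associative algebra on these symbols, modulo the words of total weight greater than $t$. Let $\g\subset\mathcal A$ be the nilpotent Lie algebra that they generate, with the rational structure that they define. Let $\Gamma$ be a lattice in $G=\exp\g$ with this rational structure. Fix rationally independent numbers $1,\theta_1,\ldots,\theta_r$, and put
\[
q_\omega(u)=\sum_{j=1}^tu^jb_{\omega,j},\qquad g(x)=\exp\Big(\sum_{\omega=1}^r\theta_\omega q_\omega(x)\Big).
\]
By (N2) and (N3), for some $M$ we can write $g(Mx)\Gamma=\eta(T^xy)$, where $(X,\mu,T)$ is a totally ergodic nilsystem and $\eta$ is continuous. The rational automorphism $\delta:b_{\omega,j}\mapsto M^jb_{\omega,j}$ sends $g(x)$ to $g(Mx)$. After replacing $\Gamma$ by $\delta^{-1}\Gamma$ and $\eta$ by $\delta^{-1}\circ\eta$, we have $g(x)\Gamma=\eta(T^xy)$.

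\emph{Proof of} (a). Define functionals $\xi_i$ on $\mathcal A$ by
\[
\xi_i(b_{1,j_1}b_{2,j_2}\cdots b_{r,j_r})=[u_1^{j_1}\cdots u_r^{j_r}]Q_i,
\]
and by $\xi_i=0$ on all other words. Then $\xi_i(q_{\omega_1}(u_1)\cdots q_{\omega_l}(u_l))$ equals $Q_i(u)$ if $(\omega_1,\ldots,\omega_l)=(1,\ldots,r)$, and equals $0$ otherwise. Since $Q$ is a relation, the functional $(\xi_1,\ldots,\xi_D)$ on $\mathcal A^D$ annihilates all products of the vectors $(q_\omega(L_i(v)))_{i\leq D}$. Hence it annihilates the rational Lie algebra $\h$ generated by these vectors. Let $H=\exp\h$.

Fix a monomial $u_1^{j_1}\cdots u_r^{j_r}$ of $Q_1$ of degree $t$, and let $\zeta=[b_{1,j_1},\ldots,b_{r,j_r}]$. Then $\xi_1(\zeta)\neq0$, so $(\zeta,0,\ldots,0)\notin\h$. Each of the countably many cosets $H\gamma$, $\gamma\in\Gamma^D$, therefore contains $(\exp(\tau\zeta),1,\ldots,1)$ for at most one $\tau\in\R$. Choose $z=\exp(\tau\zeta)$ with $(z,1,\ldots,1)\notin H\Gamma^D$.

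The set $H\Gamma^D/\Gamma^D$ is closed and contains all the points $(g(L_i(v))\Gamma)_{i\leq D}$. It is disjoint from $zO\times O^{D-1}$ for a sufficiently small open neighbourhood $O$ of the identity coset. So (a) holds with $U=\eta^{-1}(O)$ and $U'=\eta^{-1}(zO)$.

\emph{Proof of} (b). Apply Lemma \ref{equi} to the pure map $(x,h)\mapsto(g(x+\epsilon\cdot h))_{\epsilon\in\{0,1\}^t}$ on $\Z^{1+t}$, and call the resulting group $H'$. For nonempty $J\subset\{1,\ldots,t\}$, the coefficient of $\prod_{l\in J}h_l$ in $q_\omega(x+\epsilon\cdot h)$ is $|J|!\,b_{\omega,|J|}\prod_{l\in J}\epsilon_l$. Partition $\{1,\ldots,t\}$ into sets of sizes $j_1,\ldots,j_r$ and take the bracket of the corresponding coefficients. This shows that the Lie algebra of $H'$ contains $(\epsilon_1\cdots\epsilon_t\,\zeta)_\epsilon$. So $m_{H'}$ is invariant under $z$ acting only on the coordinate $\epsilon=(1,\ldots,1)$.

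Let $F\in C(G/\Gamma)$ and put $F'=F-F(z\,\cdot)$. By unique ergodicity and well distribution,
\[
\|F'\circ\eta\|_{U^t}^{2^t}=\int\bigotimes_{\epsilon\in\{0,1\}^t}F'\,dm_{H'}.
\]
The integral is zero by the invariance just proved, so $\E(F'\circ\eta\,|Z_{t-1})=0$. Letting $F$ increase to $1_{zO}$ gives (b). Finally, $y\in U$ and $\mu(U')=\mu(U)>0$, so both sets are nonempty.
\end{proof}

\begin{proof}[Completion of the proof of Theorem \ref{A}]
It remains to prove the ``only if'' directions. Take $(L,t)=(L^{(2)},\kappa(p))$ for (i) and $(L,t)=(L^{(1)},c(p))$ for (ii), and let $1\leq k<t$. After reordering the $p_i$, Proposition \ref{lower} applies.

The open set $W=\pi_k^{-1}((\pi_kU')^\circ)$ is $Z_{t-1}$-measurable, and it meets $U'$ by semiopenness. By (b), $\mu(U\cap W)=\mu(U'\cap W)>0$. So $U''=U\cap W$ is a nonempty open set, and $E=R_p(U'',\ldots,U'')$ is syndetic by Theorem \ref{psz}. Since $\pi_kU''\subset\pi_kU\cap\pi_kU'$, we have
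\[
E\subset R_p^k(U',U,\ldots,U).
\]
The orbit of $y$ is dense. For $L^{(1)}$, property (a) therefore says that $R_p(U',U,\ldots,U)$ is empty, so \eqref{lift} fails. For $L^{(2)}$, it says that $R_p(U',U,\ldots,U)$ is disjoint from $R_p(U,\ldots,U)$. The latter set contains $E$, so \eqref{small} fails.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
By Theorem \ref{key}(a), the complexity is at most $c(p)$. If $t=c(p)\geq1$, apply Proposition \ref{lower} to $L^{(1)}$. Take $f_1=1_U-1_{U'}$ and $f_i=1_U$ for $i\geq2$. Then $\E(f_1|Z_{t-1})=0$, while $I(n)=\mu(\bigcap_iT^{-p_i(n)}U)$ has positive lower average by Theorem \ref{psz}. So the complexity equals $c(p)$.

For the last assertion, the averages converge in $L^2$ to a bounded function $f_0$ by \cite{Lei05c}. Apply Theorem \ref{key}(a) to the tuple $(0,q_1,\ldots,q_\ell)$ and the suitably rescaled functions $f_0,\ldots,f_\ell$. By Theorem \ref{A}(iii) we may take $s=\ell-1\geq1$. This gives $\int f_0^2\,d\mu=0$.
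\end{proof}

\appendix

\section{Proof of Theorem \ref{C}}\label{example}

Let
\[
\ell_1(n)=3n^3+4n^2+n,\qquad\ell_2(n)=4n^3+2n^2,\qquad\ell_3(n)=5n^3+4n^2+n.
\]
Expanding gives
\begin{equation}\label{pyth}
\ell_1(n)\ell_1(m)+\ell_2(n)\ell_2(m)-\ell_3(n)\ell_3(m)=-2nm(n-m)^2.
\end{equation}
The quartic on the right disappears when $n=m$, and this is what separates $c$ from $w$. Let $p$ consist of the fourteen polynomials
\[
p_{0,j}=jn\quad(0\leq j\leq4),\qquad p_{l,j}=n^{100^l}+j\ell_l(n)\quad(1\leq l\leq3,\ 0\leq j\leq2).
\]
Below, $x,n,h,u$ are vectors of $r$ variables, and $\ell_l$ is applied coordinatewise. We put $\ell_0(n)=n$, $m_0=4$ and $m_1=m_2=m_3=2$.

\subsection{A relation of degree four}

Every form $R$ of degree $m$ satisfies
\begin{equation}\label{diff}
\frac1{m!}\sum_{j=0}^m(-1)^{m-j}\binom mjR(x+jh)=R(h).
\end{equation}
Take $r=2$, $R_0=2u_1u_2(u_1-u_2)^2$ and $R_1=R_2=-R_3=u_1u_2$. Put $Q_{l,j}=(-1)^j\binom{m_l}jR_l/m_l!$. By \eqref{diff} and \eqref{pyth}, $S_Q=\sum_{l=0}^3R_l(\ell_l(n))=0$. So $c(p)\geq4$. Also $w(p)\geq3$, because the fourth difference of a cubic vanishes.

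\subsection{The leading terms of all relations}

We need the following converse to \eqref{diff}. If $\sum_{j=0}^mQ_j(x+jh)=R(h)$, then $R$ and all the $Q_j$ have degree at most $m$, and the degree $m$ part of $Q_j$ is $(-1)^{m-j}\binom mj/m!$ times that of $R$. To prove this, take the homogeneous parts of degree $e$ and substitute $x=\alpha u$ and $h=\beta u$, with $\alpha,\beta$ scalars. The $m+2$ binary forms $\beta^e$ and $(\alpha+j\beta)^e$ are linearly independent for $e>m$. For $e=m$ they satisfy only the linear relation given by \eqref{diff}.

Now let $r$ be arbitrary and suppose that $S_Q=0$. By Theorem \ref{A}(iii), $\deg Q\leq12$. Put $P_l(x,n)=\sum_jQ_{l,j}(x+j\ell_l(n))$. With new vectors of variables $y_1,y_2,y_3$, the polynomial
\[
P_0(x,n)+\sum_{l=1}^3P_l(x+y_l,n)
\]
has degree less than $100$ in each variable. It vanishes under the substitution $y_{l,a}=n_a^{100^l}$, so by uniqueness of expansions in base $100$ it vanishes identically. Hence no $P_l$ depends on $x$. As $\ell_l$ is nonconstant, it follows that $\sum_jQ_{l,j}(x+jh)=R_l(h)$ for some polynomial $R_l$. By the previous paragraph $\deg R_l\leq m_l$, and we have
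\begin{equation}\label{Rs}
R_0(n)+\sum_{l=1}^3R_l(\ell_l(n))=0.
\end{equation}
Let $R$ be the quartic part of $R_0$. The previous paragraph also shows that $\deg Q\leq4$, with equality exactly when $R\neq0$, and that the quartic part of $Q_{0,0}$ is $R/24$. In particular, $c(p)=4$.

By \eqref{Rs}, no monomial of $R$ involves more than two variables. Fix $a\leq b$, and for $l=1,2,3$ let $\beta_l$ be the coefficient of $u_au_b$ in $R_l$. The coefficients of $n_a^3n_b^3$ and $n_a^3n_b^2$ in \eqref{Rs} give
\[
9\beta_1+16\beta_2+25\beta_3=0,\qquad12\beta_1+8\beta_2+20\beta_3=0.
\]
So $(\beta_1,\beta_2,\beta_3)$ is a multiple of $(1,1,-1)$. By \eqref{pyth},
\begin{equation}\label{span}
R\in\mathcal V:=\operatorname{span}\{u_au_b(u_a-u_b)^2:1\leq a<b\leq r\}.
\end{equation}
For $r=1$ this forces $R=0$, so $w(p)=3$.

\subsection{The value of $\kappa(p)$}

We know that $\kappa(p)\in\{4,5\}$. Suppose that $\deg Q=5$ and that $S_Q$ does not depend on $x$. Then $S_{\partial_aQ}=0$ for every $a$, and some $\partial_aQ$ has degree $4$. So the quintic part $P$ of $Q_{0,0}$ is nonzero, and all its partial derivatives lie in $\mathcal V$ by \eqref{span}.

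Every monomial of an element of $\mathcal V$ involves exactly two variables. This excludes from $P$ the monomials $u_a^5$ and $u_a^4u_b$, as well as all monomials in three or more variables. Thus $P=\sum_{a\neq b}\sigma_{ab}u_a^3u_b^2$. In $\partial_aP$, the coefficient of $u_a^2u_b^2$ is $3\sigma_{ab}$ and that of $u_a^3u_b$ is $0$. In an element of $\mathcal V$, the first of these coefficients is $-2$ times the second. Hence $P=0$, a contradiction. So $\kappa(p)=4$.\qed

\section{The exceptional set can have large density}\label{density}

A measure-theoretic counterpart of the next example, also based on sums of Cantor sets, is due to Ouyang, Qiu and Ye \cite[Theorem A]{OQY}.

\begin{proposition}
Let $p=(0,n)$ and $\varepsilon>0$. There are a minimal system and open sets $U,V$ such that $\N\subset R_p^\infty(U,V)$, while $|R_p(U,V)\cap[1,N]|\leq\varepsilon N$ for every $N\in\N$.
\end{proposition}

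\begin{proof}
Let $(Y,S)$ be a nontrivial minimal weakly mixing system, and let $\Z_3$ denote the $3$-adic integers. The map $T(z,y)=(z+1,Sy)$ on $X=\Z_3\times Y$ is minimal, because minimal distal and minimal weakly mixing systems are disjoint \cite{Fur}. Proximal pairs are dense in $Y^2$, so every map onto a distal factor is constant on each set $\{z\}\times Y$. Hence $X_\infty=\Z_3$.

Write each $j\in\N$ as $k_j+k_j'$, where the base $9$ digits of $k_j$ lie in $\{0,1,2\}$ and those of $k_j'$ lie in $\{0,3,6\}$. Fix $s\in\N$ with $5\cdot3^{-s}\leq\varepsilon$, let $s_j=s+j$, and put
\[
I_j=k_j+4\cdot9^{s_j}+9^{s_j+1}\Z_3,\qquad I_j'=k_j'-4\cdot9^{s_j}+9^{s_j+1}\Z_3.
\]
Choose nonempty open sets $W_j,W_j'\subset Y$ with $S^jW_j\cap W_j'=\emptyset$. Let
\[
U=\bigcup_j(-I_j)\times W_j,\qquad V=\bigcup_jI_j'\times W_j'.
\]
Since $n\in I_n+I_n'$ for every $n\in\N$, we have $\N\subset R_p^\infty(U,V)$.

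If $n\in\N\cap R_p(U,V)$, then $n\in I_j+I_l'$ for some $(j,l)\neq(n,n)$. Put $i=\min(j,l)$. The digit of $n$ at $9^{s_i}$ lies in $\{1,4,7\}$ if $j<l$, and in $\{5,6,7\}$ if $l<j$. If $j=l$, then $n\equiv j\pmod{9^{s_i+1}}$ and $n\neq j$. In every case $n\geq9^{s_i}$. Moreover, for a given $i$, the integer $n$ lies in one of at most $2\cdot3^{s_i+1}+1\leq3^{s_i+2}$ residue classes modulo $9^{s_i+1}$. So the number of such $n\leq N$ is zero if $N<9^{s_i}$, and otherwise is at most
\[
3^{s_i+2}(9^{-s_i-1}N+1)\leq10\cdot3^{-s_i}N.
\]
Summing over $i\in\N$ gives at most $5\cdot3^{-s}N\leq\varepsilon N$.
\end{proof}

\end{document}
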